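\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\overline{\Omega}}
\newcommand{\thr}{\theta_{\mathrm r}}
\newcommand{\tha}{\theta_{\mathrm a}}
\newcommand{\thrc}{\theta^{\circ}_{\mathrm r}}
\newcommand{\thac}{\theta^{\circ}_{\mathrm a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Limit shapes of capillary drops]{Limit shapes of capillary drops on periodic rough surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{capillarity, contact angle hysteresis, pinning, facets, homogenization}

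\begin{abstract}
We study liquid drops of prescribed volume in $\R^3$ on a periodically rough and chemically patterned solid, in the Wenzel regime, as the period tends to zero. We prove that the pinned apparent contact angles in each direction form a closed interval, whose endpoints are continuous at irrational directions. We then give a criterion for a smooth, strictly stable drop to be a limit of local minimizers of the capillary energy. The criterion is sufficient with strict inequalities and, except at the endpoints of rational facets, necessary with weak inequalities. No convexity, symmetry or graph structure is assumed. Every smooth bounded planar domain is a limiting wetted region on some patterned plane, and some patterns force macroscopic facets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $h$ and $\beta$ be smooth $\Z^2$-periodic functions on $\R^2$ with $\max h=0$, and write points of $\R^3$ as $p=(x,z)$. A liquid drop $E$ in the region $\Omega_\ep=\{z>\ep h(x/\ep)\}$ above a rough solid has the energy
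\begin{equation}\label{e.energy}
F_\ep(E)=P(E;\Omega_\ep)-\int_{\partial\Omega_\ep}\beta(x/\ep)\,\mathbf 1_E\,d\mathcal H^2 ,
\end{equation}
where $P$ is the perimeter. Critical points at fixed volume solve
\begin{equation}\label{e.EL}
\begin{cases}
\dv\nu=\lambda&\text{on }\partial E\cap\Omega_\ep,\\
\nu\cdot N=\beta(x/\ep)&\text{on the contact line.}
\end{cases}
\end{equation}
Here $\nu$ is the outer normal of the liquid, $N$ is the upward normal of the solid, and the constant $\lambda$ is the pressure. We assume throughout that
\begin{equation}\label{e.wenzel}
|\beta|\sqrt{1+|\nabla h|^2}\le\kappa<1 .
\end{equation}
This places us in the Wenzel regime, where neither phase is trapped in the grooves beneath the other. For a flat solid it is the usual partial wetting condition $|\beta|<1$.

As $\ep\to0$, global minimizers converge to spherical caps with the Cassie--Wenzel angle $\bar\theta$, defined by
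\[
\cos\bar\theta=\int_{[0,1]^2}\beta\sqrt{1+|\nabla h|^2}\,dx .
\]
Drops in experiments are only metastable, and on patterned surfaces they may look polygonal \cite{Raj}. We ask which shapes are limits of \emph{local} minimizers. Feldman \cite{F} studied this question for the Alt--Caffarelli functional, a small angle model for \eqref{e.energy}, with Dirichlet data and convex geometry. We treat the capillary problem itself.

For $e\in S^1$ and $\theta\in(0,\pi)$ put $\ell_{e,\theta}(p)=x\cdot e+z\cot\theta$. Following \cite{LFO}, we call $\theta$ \emph{pinned} in direction $e$ if \eqref{e.EL}, with $\ep=1$ and $\lambda=0$, has a solution with only liquid in $\{\ell_{e,\theta}<-C\}$ and only vapor in $\{\ell_{e,\theta}>C\}$, for some $C$. Solutions are understood here in the viscosity sense.

The extreme pinned angles are the receding and advancing angles $\thr(e)$ and $\tha(e)$. We need a second pair of thresholds, given in Definition~\ref{d.barrier}. Roughly, $\thrc(e)$ is the smallest apparent angle at which a bounded protrusion of the liquid in direction $e$ can resist receding, and $\thac(e)$ is the corresponding threshold for a protrusion of the vapor. A direction is \emph{rational} if it is parallel to a vector of $\Z^2$.

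\begin{theorem}\label{t.angles}
The thresholds satisfy $0<\thr\le\thrc\le\bar\theta\le\thac\le\tha<\pi$ on $S^1$, and have the following properties.
\begin{enumerate}[label=(\roman*)]
\item The set of pinned angles in direction $e$ is $[\thr(e),\tha(e)]$. For angles in the open interval, the solution can be chosen smooth and energy minimizing near each point.
\item $\thr$ and $\thac$ are lower semicontinuous. $\thrc$ and $\tha$ are upper semicontinuous.
\item For each $\gamma>0$ we have $\thrc-\thr\le\gamma$ and $\tha-\thac\le\gamma$ outside a finite set of rational directions. At irrational directions $\thrc=\thr$, $\thac=\tha$, and all four functions are continuous.
\end{enumerate}
\end{theorem}

We now describe the limit shapes. A \emph{smooth drop} is a set $E=\hat E\cap\{z>0\}$, where $\hat E$ is a bounded smooth open set whose boundary crosses $\{z=0\}$ transversally. It has a free surface $\Sigma=\partial\hat E\cap\{z\ge0\}$, a wetted region $D=\hat E\cap\{z=0\}$, and a contact line $\Gamma=\partial D$. For $x\in\Gamma$, let $e(x)$ be the outer normal of $D$ and $\theta(x)\in(0,\pi)$ the contact angle, so that $\nu=(e\sin\theta,\cos\theta)$. We say that $E_\ep$ \emph{converges} to $E$ if the closures of both the liquid and the vapor regions converge in Hausdorff distance.

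A \emph{facet} is a maximal straight segment of positive length in $\Gamma$. A point $x\in\Gamma$ is \emph{convex} (respectively \emph{concave}) if it is a local maximum (respectively minimum) of $y\mapsto y\cdot e(x)$ on $\Gamma$ and is not interior to a facet. Our criterion, with a margin $\gamma\ge0$, is
\begin{equation}\label{e.criterion}
\begin{cases}
\thr(e(x))+\gamma\le\theta(x)\le\tha(e(x))-\gamma&\text{at every }x\in\Gamma,\\
\theta(x)\ge\thrc(e(x))+\gamma&\text{at convex points,}\\
\theta(x)\le\thac(e(x))-\gamma&\text{at concave points.}
\end{cases}
\end{equation}
The last two lines add information only where $e(x)$ is rational.

\begin{theorem}\label{t.necessary}
Suppose that classical solutions of \eqref{e.EL}, with arbitrary pressures, converge to a smooth drop along a sequence $\ep\to0$. Then $\Sigma$ has constant mean curvature. Moreover \eqref{e.criterion} holds with $\gamma=0$, with the possible exception of the last two lines at endpoints of facets with rational normal.
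\end{theorem}

The main result is the converse. A smooth drop is \emph{strictly stable} if $\Sigma$ has constant mean curvature and
\[
Q(u)=\int_\Sigma|\nabla u|^2-|\mathrm{II}|^2u^2>0\qquad\text{for all }0\ne u\in H^1_0(\Sigma)\text{ with }\int_\Sigma u=0 .
\]
This is stability with both the volume and the contact line held fixed.

\begin{theorem}\label{t.main}
Let $E$ be a strictly stable smooth drop which satisfies \eqref{e.criterion} for some $\gamma>0$. Then for all small $\ep$ there is a classical solution $E_\ep$ of \eqref{e.EL} with $|E_\ep|=|E|$ which is an $L^1$-local minimizer of $F_\ep$ among sets of this volume, and $E_\ep$ converges to $E$ as $\ep\to0$.
\end{theorem}

Thus, for strictly stable smooth drops without rational facets, only the case of zero margin is left undecided. That case includes every surface on which the pinning interval reduces to a point in some direction. The next theorem shows that the margin can be large, and that facets are a macroscopic phenomenon.

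\begin{theorem}\label{t.examples}
Let $h=0$.
\begin{enumerate}[label=(\roman*)]
\item Given $0<\theta_1<\theta_2<\pi$, there is a pattern $\beta$ with $\thrc\le\theta_1$ and $\thac\ge\theta_2$ in all directions. Hence every strictly stable smooth drop is a limit of local minimizers for some $\beta$. Every bounded smooth domain of $\R^2$ is the wetted region of such a drop.
\item There are a pattern $\beta$ and an angle $\theta_\sharp$ with the following two properties. Some smooth limit of volume-constrained local minimizers has $\max_\Gamma\theta>\theta_\sharp$. In every smooth limit of classical solutions, each point with $\theta(x)>\theta_\sharp$ is interior to a facet.
\end{enumerate}
\end{theorem}

The first difficulty in the proofs is to make a subsolution strict. For the Alt--Caffarelli problem one multiplies by a constant, and \eqref{e.EL} has no such symmetry. Strictness is needed to bend the contact line, and also to absorb the pressure created by the volume constraint. In Section~\ref{s.bending} we replace each point of a subsolution by an off-center ball whose radius grows exponentially with height. A computation special to two-dimensional interfaces shows that the result is strict, for all contact angles and without any regularity of the subsolution.

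The second idea is to define $\thrc$ by a single compact subsolution. One can cut such a set out of any sequence of solutions near a convex point of its limit. Conversely, unions of its lattice translates produce subsolutions along curved contact lines at all larger scales. This is why the same threshold appears in Theorems~\ref{t.necessary} and~\ref{t.main}.

\subsection{Literature and motivation}
Global minimizers of \eqref{e.energy} were homogenized by Alberti and DeSimone \cite{AD1}, Caffarelli and Mellet \cite{CM1}, and Feldman and Kim \cite{FK1}. Caffarelli and Mellet \cite{CM2} constructed non-spherical limits of local minimizers for flat patterns of essentially laminar type. The quasistatic model of \cite{AD2} takes the hysteresis interval as given.

Pinning in general periodic media has been analyzed for the Alt--Caffarelli problem by Caffarelli and Lee \cite{CL}, Kim \cite{K} and Feldman \cite{F}, and for a lattice model by Feldman and Smart \cite{FS}. The closest work is \cite{F}, where the idea of a second, smaller pinning interval originates. That paper proves a sufficient condition for convex limit shapes and leaves its necessity open. It also conjectures that the second interval is given by the semicontinuous envelopes of the first. We neither use nor prove the analogue of that conjecture.

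Feldman and Kim \cite{FK2} computed the pinning interval for dilute defects, and list the capillary problem as open. Lin, Feldman and Osting \cite{LFO} recently computed the capillary hysteresis interval numerically. They propose the first line of \eqref{e.criterion} as the effective model, and conjecture that the pinned angles form a closed interval in $(0,\pi)$. Theorem~\ref{t.angles} proves this conjecture under \eqref{e.wenzel}, with viscosity solutions at the endpoints.

We adapt several known techniques. Sup-convolutions of variable radius, and the use of a conformal map to analyze them, are due to Caffarelli \cite{C}. Test functions adapted to a contact angle appear in Barles \cite{B}. The counting argument in Lemma~\ref{l.thick} comes from Caffarelli and de la Llave \cite{CdlL}, and the sewing in Section~\ref{s.irr} follows the strategy of \cite{F}. Lemma~\ref{l.stable} is a version of results of White \cite{W} and Grosse-Brauckmann \cite{GB}.

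\section{Background}

\subsection{Notation}
We write $\Omega=\Omega_1$ and $F=F_1$, and call $\partial\Omega$ the \emph{wall}. Notions defined for $\ep=1$ are transferred to other $\ep$ by scaling, under which a pressure $\Lambda$ in $\Omega_\ep$ corresponds to a pressure $\ep\Lambda$ in $\Omega$. We regard $\beta$ and $N$ as functions on $\R^3$ independent of $z$, so that \eqref{e.wenzel} reads $|\beta|\le\kappa N_3$.

Interiors of subsets of $\Om$ are relative to $\Om$. For measurable $E\subset\Omega$, the supports of $\mathbf 1_E$ and $\mathbf 1_{\Omega\setminus E}$ are denoted $\overline E$ and $V(E)$. The \emph{upper limit} of sets $W_n$ is the set of cluster points of sequences $p_n\in W_n$. We put $\nu_\phi=\nabla\phi/|\nabla\phi|$. If $\phi=d(x)+g(z)$ with $|\nabla d|=1$, then
\begin{equation}\label{e.curv}
\dv\nu_\phi=\frac{\Delta d}{(1+g'^2)^{1/2}}+\frac{g''}{(1+g'^2)^{3/2}} .
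\end{equation}

Exchanging liquid and vapor replaces $\beta$ by $-\beta$. We call the resulting notions and statements \emph{dual}, and prove only one statement of each dual pair.

\subsection{Viscosity solutions}

\begin{definition}\label{d.sub}
A closed set $W\subset\Om$ is a \emph{$\lambda$-subsolution} in an open set $U\subset\R^3$ if the following holds. Whenever $\phi\in C^2$, the restriction $\phi|_W$ has a local maximum at $p\in W\cap U$, and $\nabla\phi(p)\ne0$, we have
\[
\dv\nu_\phi(p)\le\lambda,\qquad\text{or}\qquad p\in\partial\Omega\ \text{ and }\ \nu_\phi\cdot N\le\beta\ \text{ at }p.
\]
A \emph{subsolution} is a $0$-subsolution. A \emph{viscosity solution} of \eqref{e.EL} consists of a $\lambda$-subsolution $W$ (the liquid) and a dual $(-\lambda)$-subsolution $V$ (the vapor), with $W\cup V=\Om$ and $|W\cap V|=0$.
\end{definition}

By the usual perturbation of strict maxima, closures of unions of $\lambda$-subsolutions are $\lambda$-subsolutions. So are upper limits of $\lambda_n$-subsolutions when $\lambda_n\to\lambda$.

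A set $\Om\cap\{\psi\le0\}$ is a $\lambda$-subsolution if on $\{\psi=0\}$ we have $\nabla\psi\neq0$, $\dv\nu_\psi\le\lambda$, and $\nu_\psi\cdot N\le\beta$ at wall points. Indeed, at a maximum on the contact line, $\nu_\phi$ is a nonnegative combination of $\nu_\psi$ and $-N$, so that $\nu_\phi\cdot N\le\nu_\psi\cdot N$. In particular classical solutions are viscosity solutions.

\begin{definition}
Let $\lambda\ge0$. A closed set $O\subset\Om$ is \emph{$\lambda$-strict} at $q\in O$ if no dual $\lambda$-subsolution near $q$ contains $q$ while avoiding the interior of $O$ near $q$.
\end{definition}

Strictness is automatic at interior points. It persists when $O$ is enlarged or $\lambda$ is decreased. A set which is $0$-strict at each of its points in $U$ is a subsolution in $U$. For if $\phi$ violates Definition~\ref{d.sub} at a strict maximum $q$, then $q$ is not interior to $O$, and $\Om\cap\{\phi\ge\phi(q)\}$ is a dual subsolution near $q$.

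\subsection{Energy minimizers}
The field $Y=(\beta/N_3)e_3$ is divergence free, with $Y\cdot N=\beta$ and $|Y|\le\kappa$. Hence, for sets of finite volume and perimeter,
\begin{equation}\label{e.coercive}
F(E)=\int_{\Omega\cap\partial^*E}(1-Y\cdot\nu)\,d\mathcal H^2\ge(1-\kappa)P(E;\Omega)\ge c|E|^{2/3}.
\end{equation}
In particular $F$ is lower semicontinuous, and all the obstacle problems below have minimizers. If $u$ is $1$-Lipschitz and $v(s)=|E\cap\{u<s\}|$, then \eqref{e.coercive} and the coarea formula give, for almost every $s$,
\begin{equation}\label{e.cut}
F(E)-F(E\setminus\{u<s\})\ge c\,v(s)^{2/3}-2v'(s).
\end{equation}

We call $E$ \emph{inward $\lambda$-minimizing} in $U$ if $F(E)\le F(E\setminus Z)+\lambda|Z|$ for all $Z\subset E$ compactly contained in $U$. For unbounded $E$ the energies are computed locally. \emph{Outward} minimality is the dual property of $\Omega\setminus E$. We omit $\lambda$ when it is zero.

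\begin{lemma}\label{l.density}
Let $E$ be inward $\lambda$-minimizing in $B_r(q)$. Then $\overline E$ is a $\lambda$-subsolution there. If $|\lambda|r\le c$ and $q\in\overline E$, then
\[
|E\cap B_r(q)|\ge cr^3,\qquad P(E;\Omega\cap B_r(q))\le Cr^2 .
\]
The constants depend only on $\kappa$ and $\|\nabla h\|_\infty$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ violates Definition~\ref{d.sub} at a strict maximum $p$. For almost every small $s>0$, the part $Z$ of $E\cap\{\phi>\phi(p)-s\}$ near $p$ has positive volume. The divergence theorem gives $\lambda|Z|<\int_Z\dv\nu_\phi\le F(E)-F(E\setminus Z)$, a contradiction. The volume bound follows by integrating \eqref{e.cut} with $u=|\cdot-q|$. The perimeter bound follows from \eqref{e.coercive} by removing $E\cap B_s(q)$ and letting $s\uparrow r$.
\end{proof}

We use the following regularity theorem in $\R^3$ \cite{T,DPM1,DPM2}. If $F(E)\le F(E')+\Lambda|E\Delta E'|$ for all perturbations $E'$ in small balls, then the interface of $E$ is a $C^{1,\alpha}$ surface up to the wall and satisfies $\nu\cdot N=\beta$ there. If its mean curvature is constant, it is smooth by Schauder theory.

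\section{Bending the interface}\label{s.bending}

Put $b=\beta N$ and $a_0=\frac14\min(N_3-|\beta|)>0$. For a small positive function $\rho$ and a closed set $W\subset\Om$, define
\[
\Psi(p)=p-\rho b+C_1\rho^2N,\qquad B^\rho_p=\overline B_{\rho(p)}(\Psi(p)),\qquad W^\rho=\Om\cap\bigcup_{p\in W}B^\rho_p .
\]
The constant $C_1=C_1(h,\beta)$ is fixed in the proof below. Since $|b|\le\kappa$, the point $p$ is interior to $B^\rho_p$, and $B^\rho_p\subset B_{3\rho}(p)$. We write $\tr_T$ for the trace of a quadratic form on a plane $T$.

\begin{lemma}\label{l.bend}
For each $m\in(0,1)$ there is $K\ge1$ with the following property. Let $\rho=\exp(Kf)$ with $f$ smooth. Suppose that at $p\in W$ we have $0\le\lambda\le\rho\le K^{-4}$ and
\begin{equation}\label{e.weight}
|\nabla f-e_3|\le a_0,\qquad|D^2f|\le1,\qquad\tr_TD^2f\ge m\ \text{ for every plane }T.
\end{equation}
If $W$ is a $\lambda$-subsolution near $p$, then $W^\rho$ is $\lambda$-strict at every $q\in B^\rho_p\cap\Om$.
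\end{lemma}

\begin{proof}
Suppose that a dual $\lambda$-subsolution $V$ violates strictness at $q$. Then
\[
\Phi(p',q')=|q'-\Psi(p')|-\rho(p')
\]
has a local minimum $0$ on $W\times V$ at $(p,q)$. Let $\nu=(q-\Psi(p))/\rho(p)$, let $\Pi$ be the orthogonal projection onto $T=\nu^\perp$, and put $a=\Pi\nabla f(p)$ and
\[
w(p')=\nu\cdot\Psi(p')+\rho(p')=\nu\cdot p'+\rho\,(1-b\cdot\nu)+C_1\rho^2N\cdot\nu .
\]
From now on functions are evaluated at $p$. Because $K^4\rho\le1$, the constants in the error terms do not depend on $K$. We have $D_q\Phi=\nu$, $D_p\Phi=-\nabla w$, and
\begin{equation}\label{e.tilt}
\nu_w=\nu+K\rho(1-b\cdot\nu)a+O(\rho).
\end{equation}
The test normals for $W$ at $p$ and for $V$ at $q$ are $\nu_w$ and $-\nu$ respectively.

1. \emph{The boundary alternatives fail.} We have $q-p=\rho(\nu-b+C_1\rho N)$. Expand $z-h(x)$ about $p$ and use $p,q\in\Om$. With $C$ independent of $C_1$, this gives
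\[
\nu\cdot N-\beta+C_1\rho\le C\rho\ \text{ if }q\in\partial\Omega,\qquad
\nu\cdot N-\beta+C_1\rho\ge-C\rho\ \text{ if }p\in\partial\Omega .
\]
Fix $C_1$ so large that the first inequality implies $\nu\cdot N(q)<\beta(q)$. This excludes the boundary alternative for $V$.

Now let $p\in\partial\Omega$. If $\nu\cdot N>\beta+a_0$, then $\nu_w\cdot N>\beta$ for large $K$. Otherwise $|\nu\cdot N|\le|\beta|+a_0$, and
\[
a\cdot N=\nabla f\cdot\big(N-(\nu\cdot N)\nu\big)\ge N_3-|\nu\cdot N|-a_0\ge a_0 .
\]
Then \eqref{e.tilt} gives $\nu_w\cdot N\ge\beta-C\rho+K\rho(1-\kappa)a_0>\beta$ for large $K$. This excludes the boundary alternative for $W$.

2. \emph{The interior inequalities.} Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on the locally compact sets $W$ and $V$. For each $\delta>0$ it provides matrices $M_1,M_2$ with $\operatorname{diag}(M_1,M_2)\le D^2\Phi+\delta I$, such that $(D_p\Phi,M_1)$ and $(D_q\Phi,M_2)$ are limits of second order superjets of these functions at points tending to $p$ and $q$. The inequalities of Step 1 are strict, so the interior alternatives hold for the approximating jets. With $T'=\nu_w^\perp$, we obtain
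\[
\tr_{T'}M_1\ge-\lambda|\nabla w|,\qquad\tr_TM_2\ge-\lambda .
\]
Let $L:T'\to T$ be a conformal linear map of norm at most $2$. Test the matrix inequality on $(v_i,Lv_i)$, where $v_1,v_2$ is an orthonormal basis of $T'$. Summing and letting $\delta\to0$ gives
\begin{equation}\label{e.sums}
-C\lambda\le\rho^{-1}\big|L-\Pi D\Psi|_{T'}\big|^2-\tr_{T'}D^2w ,
\end{equation}
where $|\cdot|$ is the Frobenius norm.

3. \emph{Choice of $L$.} The angle between $T'$ and $T$ is $O(K\rho)$. So there is an isometry $\iota:T'\to T$ with $\Pi|_{T'}=\iota+O(K^2\rho^2)$. Since $D\Psi=I-K\rho\,b\otimes\nabla f+O(\rho)$, we get
\[
\Pi D\Psi|_{T'}=(I-K\rho\,\Pi b\otimes a)\,\iota+O(\rho).
\]
A $2\times2$ matrix is the orthogonal sum of a conformal and an anticonformal matrix, and the two parts have equal norms when the determinant vanishes. Let $M$ be the conformal part of $\Pi b\otimes a$, and take $L=(I-K\rho M)\iota$. The first term on the right of \eqref{e.sums} is then at most
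\[
\rho\big(\tfrac12K^2|\Pi b|^2|a|^2+CK|a|+C\big).
\]
From $D^2\rho=\rho(K^2\nabla f\otimes\nabla f+KD^2f)$ and \eqref{e.weight},
\[
\tr_{T'}D^2w\ge\rho\big((1-b\cdot\nu)(K^2|a|^2+Km)-CK|a|-C\big).
\]
The leading coefficients satisfy
\[
1-b\cdot\nu-\tfrac12|\Pi b|^2=\tfrac12(1-|b|^2)+\tfrac12(1-b\cdot\nu)^2\ge\tfrac12(1-\kappa^2).
\]
The terms $CK|a|$ can therefore be absorbed, and \eqref{e.sums} yields $\rho\,((1-\kappa)Km-C)\le C\lambda\le C\rho$. This is false for large $K$.
\end{proof}

\begin{corollary}\label{c.bend}
Given $L\ge1$ and $\tau>0$, there is $\lambda>0$ with the following property. Let $W\subset\Om\cap\{|d(x)|\le L,\ |z|\le L\}$ be closed, where $d$ is smooth near $W$ with $|\nabla d|=1$ and $|D^2d|\le\lambda$. Then there is a closed set $W^+\subset\Om$ which contains $W$ in its interior, lies within distance $\tau$ of $W$, and is $\lambda$-strict at each of its points $q$ for which $W$ is a $\lambda$-subsolution in $B_\tau(q)$.
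\end{corollary}

\begin{proof}
Let $m=a_0/(8L)$ and
\begin{equation}\label{e.rho}
\rho=\delta\exp\big(K(z+m(z^2+d^2))\big).
\end{equation}
Every plane $T$ satisfies $\tr_T(e_3\otimes e_3+\nabla d\otimes\nabla d)\ge1$. Hence \eqref{e.weight} holds on $W$ if $\lambda\le1/(4L)$. Choose $\delta$ small, then $\lambda$ below the minimum of \eqref{e.rho} over $|d|,|z|\le L$, and set $W^+=W^\rho$.
\end{proof}

\section{Barriers and the pinning interval}\label{s.barriers}

\subsection{The four thresholds}
Put $S_H(e)=\{x\cdot e>-H,\ z<H\}$.

\begin{definition}\label{d.barrier}
An \emph{$(e,\theta,C)$-barrier of size $H\in(0,\infty]$} is a closed set $W\subset\Om\cap\{\ell_{e,\theta}\le C\}$ which is a subsolution in $S_H(e)$ and contains a wall point with $x\in[0,1]^2$.

Let $\thr(e)$ be the infimum of those $\theta\in(0,\pi)$ for which, with some fixed $C\ge0$, there are $(e,\theta,C)$-barriers of every finite size. The infimum of the empty set is taken to be $\pi$. Define $\thrc(e)$ in the same way using \emph{compact} barriers. Define $\pi-\tha(e)$ and $\pi-\thac(e)$ to be the dual versions of $\thr(-e)$ and $\thrc(-e)$.
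\end{definition}

Clearly $\thr\le\thrc$. Since $z$ is bounded below on $\Om$, a barrier for $\theta$ is also a barrier for any larger angle, with a different constant.

\begin{lemma}\label{l.blowup}
Let $W_\ep\subset\overline{\Omega_\ep}$, for a sequence $\ep\to0$, be $\Lambda$-subsolutions in a fixed neighborhood of $p_0=(x_0,0)$. Suppose that their upper limit contains $p_0$, and near $p_0$ lies in $\{\ell_{e,\theta}(p-p_0)\le a|p-p_0|^2\}$ for some $a\ge0$. Then $\theta\ge c(h,\kappa)>0$, and for every $\theta'\in(\theta,\pi)$ there is an $(e,\theta',C_0(\theta'))$-barrier of size $\infty$, where $C_0(\theta')=2+\|h\|_\infty|\cot\theta'|$.
\end{lemma}

\begin{proof}
The function $\phi=\ell_{e,\theta'}-(a+1)|x-x_0|^2+Az^2$ has a strict local maximum on the upper limit at $p_0$. For large $A$ we have $\dv\nu_\phi(p_0)>\Lambda$. Along a subsequence, $\phi|_{W_\ep}$ attains its maximum over a fixed ball at points $p_\ep\to p_0$. These must be wall points with $\nu_\phi\cdot N\le\beta$. Since $N_3>\beta$, this bounds $\theta'$, and hence $\theta$, from below.

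Choose $k_\ep\in\Z^2$ so that $p_\ep/\ep-k_\ep$ lies over $[0,1]^2$, and assume that these points converge to $p_*$. The upper limit of $W_\ep/\ep-k_\ep$ is a subsolution in $\R^3$. It contains $p_*$ and lies in $\{\ell_{e,\theta'}\le\ell_{e,\theta'}(p_*)\}$.
\end{proof}

Applying the lemma to barriers of size $1/\ep$, scaled by $\ep$, we obtain
\begin{equation}\label{e.normalized}
\theta>\thr(e)\quad\Longrightarrow\quad\text{there is an $(e,\theta,C_0(\theta))$-barrier of size $\infty$.}
\end{equation}
We also obtain $\thr\ge c$. Taking upper limits of these barriers as $e$ varies shows that $\thr$ is lower semicontinuous.

\subsection{Subsolutions along curved contact lines}
A \emph{piece} of radius $\varrho$ is a set $G=I+\overline B_\varrho\subset\R^2$, where $I$ is a point or a closed segment. Its signed distance function $d_G=\dist(\cdot,I)-\varrho$ is convex. A compact set $\Gamma_0\subset\partial G$ is \emph{adapted} to a barrier $W$ with direction $e$ if, in a neighborhood of $\Gamma_0$, the function $d_G$ is smooth and
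\begin{equation}\label{e.adapted}
|y\cdot(\nabla d_G-e)|\le1\qquad\text{for all }(y,z)\in W .
\end{equation}
This holds if $\Gamma_0$ is interior to a flat side of $G$ with normal $e$. It also holds if $W$ is compact, $G$ is a disk, and the normals on $\Gamma_0$ are close enough to $e$.

Fix a smooth open set $U\supset\Gamma_0$ compactly contained in such a neighborhood. For an $(e,\theta,C)$-barrier of finite size $H$, put
\[
d(x)=d_G(\ep x)/\ep,\qquad\ell=d+z\cot\theta,\qquad\mathcal R=\{\ep x\in U,\ d>3-H,\ z<H-3\}.
\]
Note that $D^2d=O(\ep)$ near $\mathcal R$. A barrier may be very thin. The next lemma fills it in.

\begin{lemma}\label{l.thick}
There is $C_2=C_2(C,\theta,\kappa,h)$, locally bounded in $(C,\theta)$, with the following property. If $H\ge C_2$ and $\ep$ is small, there is a closed set $X\subset\Om\cap\{\ell\le C+2\}$ which is a subsolution in $\mathcal R$ and contains $\Om\cap\{\ell\le-C_2,\ z\le H\}$.
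\end{lemma}

\begin{proof}
1. Take the union of the sets $W+k$ over all $k\in\Z^2\cap\ep^{-1}G$, and let $Z$ be its part within distance $1$ of $\mathcal R$. For $(x,z)\in Z\cap(W+k)$, convexity and \eqref{e.adapted} give
\[
d(x)\le(x-k)\cdot\nabla d(x)\le(x-k)\cdot e+1 .
\]
Thus $(x-k,z)\in S_H(e)$ and $\ell\le C+1$. By Corollary~\ref{c.bend}, $Z$ is interior to a closed set $Z^+\subset\{\ell<C+2\}$ which is $0$-strict in $\mathcal R$.

Let $\mathcal O=\{\ell<C+2,\ z<H\}$. Let $E$ minimize $F$ among the subsets of $\Omega\cap\mathcal O$ which contain $\Omega\cap\mathcal O\cap(Z^+\cup\mathcal R^c)$. Put $X=\overline E$ and $V=V(E)$. The set $E$ is outward minimizing in $\mathcal O$, so $V$ is a dual subsolution there. By strictness, $V$ does not meet $Z^+\cap\mathcal R$. Hence $E$ is inward minimizing near each point of $V\cap\mathcal R$. It follows that $X$ is a subsolution in $\mathcal R$, and that $X\cap V$ is a minimal surface in $\mathcal R\cap\mathcal O\cap\Omega$. Also $V\cap\mathcal O\subset\overline{\mathcal R}$.

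2. We claim that for each $R\ge10$ there is $R'=R'(R,C,\theta,\kappa,h)$ with the following property. If $H>R'$ and $1\le n\le2R$, then $W$ contains a point $(x,n)$ with $|x|\le R'$.

Maximize $\phi=M\exp(z)-|x-Le|$ over $W\cap\{z\le n\}$. Since $N_3>\beta$, we can fix $M$ so that $\nu_\phi\cdot N>\beta$ on the wall. On $W\cap\{z\le n\}$ the function $x\cdot e$ is bounded above. So for large $L$ we have $|x-Le|\ge L/2$ there, and $\dv\nu_\phi>0$ by \eqref{e.curv}. Comparison with the wall point over $[0,1]^2$ bounds $|x|$ at the maximum by some $R'\ge2R$. The subsolution property then forces the maximum to have $z=n$.

3. We claim that, for large $C_3=C_3(C,\theta,\kappa,h)$ and $H\ge C_3$, the set $V$ contains no point $q$ with $z\le1$ and $d\le-C_3$. Suppose that it does. Given $R$, take $C_3$ so large that $B_{2R}(q)\subset\mathcal O\cap\{z<H-3\}$. By Lemma~\ref{l.density},
\[
|V\cap B_R(q)|\ge cR^3,\qquad P(E;\Omega\cap B_{2R}(q))=O(R^2).
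\]
Consider the closed unit lattice cubes which meet $V\cap B_R(q)$. For small $\ep$, only $O(R^2)$ of them come within distance $2$ of $\partial\mathcal R\cup\{z\le0\}$. Each remaining cube lies in $\mathcal R$. It meets $Z\subset X$ by Step 2, provided $C_3$ is large compared with $R'$. Hence it meets $X\cap V$, and by the monotonicity formula its unit neighborhood contains interface area at least $\pi$. So there are $O(R^2)$ cubes in total, with a constant depending only on $\kappa$ and $h$. This contradicts the volume bound when $R$ is large.

4. Minimize $\psi=\ell-z^2/H^2$ over the compact set $V\cap\overline{\mathcal R}$, if it is nonempty. If the minimum is below a sufficiently negative constant, independent of $H$, then by Step 3 it is attained in $\mathcal O\cap\{z>1\}$. There $\dv\nu_{-\psi}>0$ for small $\ep$, by \eqref{e.curv}. This is impossible for a dual subsolution. Thus $\ell>1-C_2$ on $V\cap\mathcal O$ for a suitable $C_2$.
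\end{proof}

Given $\Lambda\ge0$ and $\theta'\in(0,\pi)$, let $g(z)=z\cot\theta'-Az^2$. By \eqref{e.curv}, if $A$ is large and then $t$ is small,
\begin{equation}\label{e.profile}
|g(z)|\le\varrho/4\quad\text{and}\quad\dv\nu_{|x|+g(z)}<-\Lambda\qquad\text{for }|x|\ge\varrho/2,\ |z|\le t .
\end{equation}
The constants $A,t$ can be chosen uniformly for $(\varrho,\theta')$ in compact sets.

\begin{proposition}\label{p.curved}
Let $0<\theta<\theta'<\pi$. There is $H_0=H_0(C,\theta,\theta',\kappa,h)$ with the following property. Let $\Gamma_0\subset\partial G$ be adapted to an $(e,\theta,C)$-barrier of size $H_0$, and assume \eqref{e.profile}. Then there are a constant $C'$ and, for small $\ep$, compact sets $O_\ep\subset\overline{\Omega_\ep}\cap\{z\le t\}$ such that, within this slab,
\[
\{d_G+g\le-C'\ep\}\subset O_\ep\subset\{d_G+g\le C'\ep\}.
\]
The set $O_\ep$ is $\Lambda$-strict in $\{z<t\}$, except on a set whose upper limit as $\ep\to0$ lies in $(\partial G\setminus\Gamma_0)\times\{0\}$.
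\end{proposition}

\begin{proof}
Let $a=\cot\theta-\cot\theta'>0$, and put
\[
\psi=d+g(\ep z)/\ep=\ell-az-A\ep z^2,\qquad S=\Om\cap\{\psi\le-C_2-2,\ \ep z\le t\}.
\]
The set $S$ is a union of solids of revolution with axes over $I/\ep$. Using their defining functions as test functions, \eqref{e.profile} shows that $S$ is $\ep\Lambda$-strict away from the wall and below its top.

Let $H_1=(C+C_2+5)/a$. Choose $H_0\ge C_2+2H_1+8$ so large that $\psi\le-C_2-3$ on $\Om\cap\{d\le-H_0/2,\ z\le H_1\}$. Take $X$ from Lemma~\ref{l.thick} with $H=H_0$. Apply Corollary~\ref{c.bend}, with small $\tau$, to
\[
X_0=X\cap\{\ep x\in\overline U,\ d\ge-H_0/2,\ z\le H_1\}.
\]
For small $\ep$, the set $X_0^+$ is $\ep\Lambda$-strict except within distance $\tau$ of the three faces along which $X$ was cut. On the faces $z=H_1$ and $d=-H_0/2$ we have $\psi\le-C_2-3$, so nearby points are interior to $S$. Conversely, wall points with $\psi=-C_2-2$ and $\ep x\in U$ satisfy $\ell\le-C_2$. They lie in $X_0$, and so are interior to $X_0^+$.

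Hence $O_\ep=\ep(S\cup X_0^+)$ satisfies the stated inclusions, and it is strict below its top except within distance $O(\ep)$ of $(\partial G\setminus U)\times\{0\}$ or of $\partial U\times\{0\}$ near $\partial G$. The upper limit of the exceptional points lies in $(\partial G\setminus U)\times\{0\}$.
\end{proof}

In particular, a single finite size is enough to bound $\thrc$.

\begin{corollary}\label{c.finite}
If there is a compact $(e,\theta,C)$-barrier of size $H_0(C,\theta,\theta',\kappa,h)$, then $\thrc\le\theta'$ in a neighborhood of $e$. Consequently $\thrc$ is upper semicontinuous.
\end{corollary}

\begin{proof}
Let $G$ be the unit disk, $\Lambda=0$, and $\Gamma_0=\{e'\}$ with $e'$ close to $e$. Choose $k_\ep\in\Z^2$ at bounded distance from $e'/\ep$, with the wall point over $k_\ep$ in $O_\ep/\ep$. Fix $H$, and consider the compact set $(O_\ep/\ep-k_\ep)\cap\{z\le H\}$. For small $\ep$ it lies in $\{\ell_{e',\theta'}\le C''\}$, with $C''$ independent of $H$. Its points in $S_H(e')$ correspond to points of $O_\ep$ which converge to $(e',0)$, where $O_\ep$ is strict. So it is a barrier of size $H$.
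\end{proof}

\subsection{Plane-like solutions}

\begin{proof}[Proof of Theorem~\ref{t.angles}(i)]
After lattice translations, the two phases of a plane-like solution are a barrier and a dual barrier. So pinned angles lie in $[\thr(e),\tha(e)]$.

Conversely, let $\theta^->\thr(e)$, and choose $\theta_0\in(\thr(e),\theta^-)$ close to $\theta^-$. Apply Lemma~\ref{l.thick} to the barrier \eqref{e.normalized} for $\theta_0$, with $\Gamma_0=\{0\}$ interior to a flat side of $G$. Let $\ep\to0$ and then $H\to\infty$. The upper limit is a subsolution in $\R^3$ lying between two sets $\Om\cap\{\ell_{e,\theta_0}\le\pm C\}$. Repeat the gluing in Proposition~\ref{p.curved}, with $d=x\cdot e$, $\psi=\ell_{e,\theta^-}-\exp(-z)$, and no lateral cut. Since $\dv\nu_\psi<0$, we obtain a set $O^-$ which is $0$-strict everywhere and satisfies
\[
\Om\cap\{\ell_{e,\theta^-}\le-C\}\subset O^-\subset\{\ell_{e,\theta^-}\le C\}.
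\]
Here $C$ is uniform for $\theta^-$ in compact subsets of $(0,\pi)$. Dually we obtain a set $O^+$ for each $\theta^+<\tha(e)$.

Let $\theta\in[\thr(e),\tha(e)]$ and $R\ge1$. Choose such angles $\theta^\pm$ within $1/R$ of $\theta$. After lattice translations of bounded size, $O^-$ and $O^+$ lie in $B_{2R}$ on opposite sides of $\{\ell_{e,\theta}=0\}$, at distance at least $2$ from it. Let $E_R$ minimize the energy among sets which agree with $\{\ell_{e,\theta}<0\}$ outside $B_R$, and which contain $O^-$ and avoid $O^+$ in $B_R$. By strictness the interface touches neither obstacle in $B_R$. So $E_R$ is a smooth solution there, with interface in a slab of width independent of $R$.

Along a subsequence, $\overline{E_R}$ and $V(E_R)$ converge locally in Hausdorff distance to a subsolution $W$ and a dual subsolution $V$ which cover $\Om$. In each unit ball $E_R$ is inward or outward minimizing, so its interface has locally bounded area. By the monotonicity formula, the $s$-neighborhood of the interface has volume $O(s)$ in compact subsets of $\Omega$, uniformly in $R$. Hence $|W\cap V|=0$, and $\theta$ is pinned.

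If $\theta$ lies in the open interval, take $\theta^\pm=\theta$, so that the obstacles do not depend on $R$. An $L^1_{\rm loc}$ limit of the $E_R$ is then a constrained minimizer under compactly supported perturbations. By strictness its interface avoids the obstacles. So it is minimizing near each point, and smooth.
\end{proof}

\section{Irrational directions}\label{s.irr}

\begin{lemma}\label{l.sew}
Given $\theta$, $C$ and $H\ge2$, there is $\sigma>0$ with the following property. Let $e$ be irrational, or parallel to an irreducible $\xi\in\Z^2$ with $|\xi|\ge1/\sigma$. If there is an $(e,\theta,C)$-barrier of size $\infty$, then there is a compact $(e,\theta,C+1)$-barrier of size $H$.
\end{lemma}

\begin{proof}
Replace the barrier $W$ by the closure of $\bigcup_{k\cdot e\le0}(W+k)$. Then $W+k\subset W$ whenever $k\cdot e\le0$. Put $y=x\cdot e^\perp$ and
\[
\mathcal S=\Om\cap\overline{S_{H+2}(e)}\cap\{\ell_{e,\theta}\le C+1\}.
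\]
Both $x\cdot e$ and $z$ are bounded on $\mathcal S$. Let $\rho$ be the corresponding weight \eqref{e.rho}, with $d=x\cdot e$ and $\delta$ small. The centers of $B_p^\rho$ and $B_p^{2\rho}$ are at distance at most $\kappa\rho+3C_1\rho^2<\rho$. So there is $\tau\in(0,1)$, independent of $e$, such that
\begin{equation}\label{e.swallow}
B^\rho_p\subset\operatorname{int}B^{2\rho}_{p'}\qquad\text{for }p,p'\in\mathcal S\text{ with }|p-p'|\le\tau .
\end{equation}

1. \emph{Cross-sections where consecutive translates are close.} Cover $\mathcal S\cap\{y=0\}$ by $J$ cubes of diameter $\tau$, with $J$ independent of $e$, and let $\sigma\le1/(J+1)$. By the assumption on $e$, there are $k_\pm\in\Z^2$ with
\[
-\sigma\le k_\pm\cdot e<0,\qquad\pm k_\pm\cdot e^\perp\ge1/\sigma .
\]
The sets $W+jk_+$ decrease with $j$. So for some $j_0\in\{-J-1,\dots,-1\}$, the sets with indices $j_0$ and $j_0+1$ meet the same cubes.

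For $j\ge0$ put $W_j=W+jk_+$ and $s_{j+1}=(j-j_0)k_+\cdot e^\perp$. If $p\in W_j\cap\mathcal S$ has $y=s_{j+1}$, then $p-(j-j_0)k_+$ belongs to $(W+j_0k_+)\cap\mathcal S\cap\{y=0\}$. Therefore $p$ is within $\tau$ of $W_{j+1}$.

Define $W_j$ and $s_j$ for $j<0$ in the same way using $k_-$, and set $s_0=0$. Consecutive $s_j$ differ by at least $1/\sigma$. Since $W_j$ decreases with $|j|$, we have for all $j\in\Z$
\begin{equation}\label{e.close}
\dist(p,W_{j\pm1})\le\tau\qquad\text{for }p\in W_j\cap\mathcal S\cap\{y=s_{j\pm1}\}.
\end{equation}

2. \emph{Sewing.} The sets $Z_j=W_j\cap\mathcal S\cap\{s_{j-1}\le y\le s_{j+1}\}$ are compact, and only finitely many are nonempty. Choose smooth functions $\chi_j(y)\in[1,2]$, equal to $2$ for $|y-s_j|\le1$ and to $1$ at $s_{j\pm1}$, with first and second derivatives $O(\sigma)$. The weight $\rho$ satisfies \eqref{e.weight} with room to spare. So the weights $\chi_j\rho$ also satisfy it when $\sigma$ is small. Put
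\[
W'=\bigcup_jZ_j^{\chi_j\rho}.
\]
Let $q\in W'\cap S_H(e)$, say $q\in B_p^{\chi_j\rho}$ with $p\in Z_j\cap S_{H+1}(e)$. If $y(p)\ne s_{j\pm1}$, then $W'$ is $0$-strict at $q$ by Lemma~\ref{l.bend}. Otherwise $q$ is interior to $W'$, by \eqref{e.close} and \eqref{e.swallow}. So $W'$ is a subsolution in $S_H(e)$. It contains the original wall point, and it lies in $\{\ell_{e,\theta}\le C+1\}$ because $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.angles}(ii) and (iii)]
Part (ii) was proved in Section~\ref{s.barriers}. Fix $\theta<\theta'$. By \eqref{e.normalized}, Lemma~\ref{l.sew} and Corollary~\ref{c.finite}, the inequality $\thr(e)<\theta$ implies $\thrc(e)\le\theta'$, except at finitely many rational directions. Applying this to consecutive angles of a fine partition of $(0,\pi)$ gives the first assertion of (iii). At an irrational direction $e$ we then have
\[
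\thr(e)\le\liminf_{e'\to e}\thr(e')\le\limsup_{e'\to e}\thrc(e')\le\thrc(e)=\thr(e).\qedhere
\]
\end{proof}

\section{Limits of solutions to the $\ep$-problem}

\begin{proposition}\label{p.necessary}
Let $W_\ep\subset\overline{\Omega_\ep}$ be $\Lambda$-subsolutions which converge in Hausdorff distance to the closure of a smooth drop $E$. Then $\theta(x)\ge\thr(e(x))$ on $\Gamma$. At every convex point which does not belong to a facet, $\theta(x)\ge\thrc(e(x))$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma~\ref{l.blowup}. For the second, let $x_0$ be the given point, $e=e(x_0)$ and $\theta'>\theta(x_0)$. Use the coordinates $s=(x-x_0)\cdot e$ and $y=(x-x_0)\cdot e^\perp$. Near $(x_0,0)$ we have $\overline E=\{s\le u(y,z),\ z\ge0\}$, with $u$ smooth, $u(y,0)\le0$ and $\partial_zu(0,0)=-\cot\theta(x_0)$. Since $x_0$ is not on a facet, there are arbitrarily small $y_-<0<y_+$ with $u(y_\pm,0)<0$.

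Let $\phi=s+z\cot\theta'+Az^2$, with $A$ so large that $\dv\nu_\phi>\Lambda$ near $z=0$. Near $(x_0,0)$ we have $\phi\le s-u(y,z)+u(y,0)-cz$ for $z\ge0$. So there is a small closed box $\mathcal B$ about this point, with sides at $y=y_\pm$, such that $\phi<0$ on $\overline E\cap\partial\mathcal B$. On the other hand $\phi(x_0,0)=0$. For small $\ep$, the maximum of $\phi$ over $W_\ep\cap\mathcal B$ is therefore attained at a wall point $p_\ep$, and exceeds the values on $W_\ep\cap\partial\mathcal B$ by a fixed positive amount.

Choose $k_\ep\in\Z^2$ so that $p_\ep/\ep-k_\ep$ lies over $[0,1]^2$. The compact set $W=(W_\ep\cap\mathcal B)/\ep-k_\ep$ lies in $\{\ell_{e,\theta'}\le C_0(\theta')+1\}$. Its points coming from $\partial\mathcal B$ satisfy $\ell_{e,\theta'}\le-c/\ep$. So for fixed $H$ and small $\ep$, it is an $\ep\Lambda$-subsolution in $S_{H+2}(e)$. Corollary~\ref{c.bend}, applied to $W\cap\overline{S_{H+2}(e)}$ with $d=x\cdot e$, gives a compact $(e,\theta',C_0(\theta')+2)$-barrier of size $H$.
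\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.necessary}]
Let $\lambda_\ep$ be the pressures, $\zeta$ the signed distance to $\partial\hat E$, and $p\in\Sigma\cap\{z>0\}$. Test the liquid with $\zeta-|\cdot-p|^4$ and the vapor with $-\zeta-|\cdot-p|^4$. This shows that $\lambda_\ep$ converges to the mean curvature of $\Sigma$ at $p$. So the mean curvature is constant and the pressures are bounded. Now apply Proposition~\ref{p.necessary} and its dual. At the endpoints of facets with irrational normal, use Theorem~\ref{t.angles}(iii).
\end{proof}

The following lemma and its dual complete the proof of Theorem~\ref{t.angles}.

\begin{lemma}
We have $\thrc\le\bar\theta$ on $S^1$.
\end{lemma}

\begin{proof}
We recall the standard homogenization of global minimizers. Let $F_0$ be the energy on a flat wall with the constant coefficient $\cos\bar\theta$. Its minimum at volume $v$ is $c_0v^{2/3}$, and is attained only by spherical caps with angle $\bar\theta$ \cite[Theorem 19.21]{M}. Fix $\Lambda>c_0$ and a large ball $B$. Let $E_\ep$ minimize $F_\ep+\Lambda(1-|\cdot|)_+$ among subsets of $\Omega_\ep\cap B$. Along a subsequence, $E_\ep\to E$ in $L^1$.

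The divergence theorem for $Y$ below height $s$ gives, for almost every $s>0$,
\[
F_\ep(E_\ep)\ge P(E_\ep;\{z>s\})-\int_{\R^2}Y_3(x/\ep)\mathbf 1_{E_\ep}(x,s)\,dx .
\]
The mean of $Y_3$ is $\cos\bar\theta$. Letting $\ep\to0$ and then $s\to0$, we get $\liminf F_\ep(E_\ep)\ge F_0(E)$. A cap extended vertically down to the wall is a competitor whose energy converges to $F_0$ of the cap. So $F_0(E)+\Lambda(1-|E|)_+\le c_0$, and $E$ is a cap of unit volume.

By Lemma~\ref{l.density}, the sets $\overline{E_\ep}$ are $\Lambda$-subsolutions and converge to $\overline E$ in Hausdorff distance. Now apply Proposition~\ref{p.necessary}.
\end{proof}

\section{Limit shapes of local minimizers}

Fix a strictly stable smooth drop $E$ with mean curvature $\lambda$, and set $\Lambda=|\lambda|+1$. Let $\zeta$ and $d_D$ be the signed distances to $\partial\hat E$ and $\Gamma$, negative inside.

Given $\gamma>0$, choose $r$ much smaller than the width of a tubular neighborhood of $\Gamma$, and such that $\theta$ varies by at most $\gamma/4$ over distances $10r$. Let $G\subset\overline D$ be a piece of radius in $[r/4,r]$. We call an angle $\theta'\in[\gamma/4,\pi-\gamma/4]$ \emph{subcritical} for $G$ if $\theta'\le\theta(x)-\gamma/4$ at all $x\in\Gamma$ within distance $4r$ of $G$.

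Near $\Gamma$, the surface $\Sigma$ has the form $d_D+z\cot\theta=O(z^2)$, with $\theta$ evaluated at the nearest point of $\Gamma$. Also $d_D\le d_G$. So if $\theta'$ is subcritical and $t$ in \eqref{e.profile} is small enough, uniformly in $G$ and $\theta'$,
\begin{equation}\label{e.inside}
\zeta\le-c\gamma z\qquad\text{on the solid }\{d_G+g\le0,\ 0\le z\le t\}.
\end{equation}

\subsection{Minimality with a fixed contact line}

\begin{lemma}\label{l.stable}
For small $\sigma>0$, the set $\hat E$ is the unique minimizer of
\[
J(E')=P(E')+\Lambda\big||E'|-|\hat E|\big|
\]
among sets with $E'\Delta\hat E\subset\{z\ge0,\ |\zeta|\le\sigma\}$.
\end{lemma}

\begin{proof}
Let $E^\sigma$ be a minimizer, and let $E'$ be any set which agrees with it in $\{z<0\}$. The set $(E'\cup\{\zeta<-\sigma\})\cap\{\zeta<\sigma\}$ is admissible. Its perimeter is at most $P(E')+C|E'\Delta E^\sigma|$, by the divergence theorem for a cutoff of $\nabla\zeta$. Hence
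\begin{equation}\label{e.almost}
P(E^\sigma)\le P(E')+\Lambda'|E'\Delta E^\sigma|
\end{equation}
with $\Lambda'$ independent of $\sigma$.

Fix any small $\gamma>0$. Let $G\subset\overline D$ be the disk of radius $r$ tangent to $\Gamma$ at $x_0$, and let $\theta'=\theta(x_0)-\gamma/2$. Use \eqref{e.profile} with $\Lambda'$ in place of $\Lambda$. Let $Z$ be the part of the solid \eqref{e.inside} outside $E^\sigma$. For small $\sigma$, it avoids the top of the solid and the points within $r/2$ of its axis. If $|Z|>0$, the divergence theorem gives
\[
P(E^\sigma\cup Z)-P(E^\sigma)\le\int_Z\dv\nu_{d_G+g}<-\Lambda'|Z|,
\]
contrary to \eqref{e.almost}. So $E^\sigma$ contains all these solids. Together with the dual argument, this gives $E^\sigma\Delta\hat E\subset\{|\zeta|\le C\gamma z\}$ for small $\sigma$.

Since $\gamma$ is arbitrary, $E^\sigma$ approaches $\hat E$ on the scale of each ball $B_{z(p)/2}(p)$ with $p\in\Sigma$, uniformly in $p$ as $\sigma\to0$. Almost minimizers which converge to a smooth set converge in $C^1$ \cite[Theorems 26.3 and 26.6]{M}. So the free surface of $E^\sigma$ is the normal graph over $\Sigma$ of a function $u$, with $u=0$ on $\Gamma$ and $\|u\|_{W^{1,\infty}}\to0$.

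Put $v=|E^\sigma|-|\hat E|$. Taylor expansion gives
\[
v=\int_\Sigma u+O(\|u\|_{L^2}^2),\qquad P(E^\sigma)-P(\hat E)-\lambda v=\tfrac12Q(u)+o(\|u\|_{H^1}^2).
\]
By strict stability and Rellich's theorem, $\frac12Q(u)+M(\int_\Sigma u)^2\ge c\|u\|^2_{H^1}$ on $H^1_0(\Sigma)$ for some $M$. For small $\sigma$ we have $\lambda v+\Lambda|v|\ge|v|\ge Mv^2$. Thus $0\ge J(E^\sigma)-J(\hat E)\ge\frac c2\|u\|_{H^1}^2$, and $u=0$.
\end{proof}

\subsection{Covering the contact line}
From now on we assume \eqref{e.criterion} with $\gamma>0$, and fix the corresponding $r$.

\begin{lemma}\label{l.cover}
For each $\eta\in(0,r/2)$ there are an open set $\mathcal P\subset\{d_D<-r/2\}$ and finitely many pieces $G_j\subset D$, of radius in $[r/4,r]$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The open set $D'=\mathcal P\cup\bigcup_j\operatorname{int}G_j$ contains $\{d_D\le-\eta\}$.
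\item For each $j$, Proposition~\ref{p.curved} applies to $G_j$, with $\Gamma_0=\partial G_j\setminus D'$ and a subcritical angle $\theta'_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The parallel curve $\Gamma_r=\{x-re(x):x\in\Gamma\}$ has the same normals as $\Gamma$. Inscribe fine polygons in its components, within Hausdorff distance $\eta/4$. Let $\mathcal P$ be the resulting approximation of $\{d_D<-r\}$, and put $r'=r-\eta/2$.

For each maximal straight side $I$ of $\mathcal P$, with outer normal $e$, take the piece $I+\overline B_{r'}$ and the angle $\theta'=\thr(e)+\gamma/2$. Each of the short arcs subtended by the edges in $I$ contains a point with normal $e$. So $\theta'$ is subcritical, by the first line of \eqref{e.criterion}. Choose a barrier of size $\infty$ for the angle $\thr(e)+\gamma/4$.

Next let $v$ be a vertex with interior angle less than $\pi$, and let $e$ belong to the closed arc of outer normals at $v$. The adjacent vertices $v_\pm$ satisfy $v_\pm\cdot e\le v\cdot e$, with one inequality strict, say for $v_+$. On the arc of $\Gamma_r$ from $v_-$ to $v_+$, take the last maximum point of $y\cdot e$. It is interior to the arc, has normal $e$, and is not interior to a straight segment. Write it as $x-re$ with $x\in\Gamma$. For $y\in\Gamma$ near $x$,
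\[
y\cdot e-r\le(y-re(y))\cdot e\le x\cdot e-r .
\]
So $x$ is a convex point, and $\thrc(e)+\gamma\le\theta(x)$.

Put $\theta'=\thrc(e)+\gamma/2$. Choose a compact barrier for the angle $\thrc(e)+\gamma/4$, of the size required by Proposition~\ref{p.curved}. Take the disk of radius $r'/2$ centered at $v+(r'/2+\tau)e$, where $0<\tau<\eta/8$. It lies in $D$ and contains $v+r'e$ in its interior, and $\theta'$ is subcritical for it. On the part of its boundary outside $B_{r'}(v)$, the normals tend to $e$ as $\tau\to0$. So this part is adapted to the barrier for small $\tau$. By compactness, the interiors of finitely many such disks cover all the points $v+r'e$. Add these disks to the list of pieces.

The set $D'$ contains $\{\dist(\cdot,\mathcal P)<r'\}$. This gives (i), and also (ii) for the disks. Finally, a point of $\partial(I+\overline B_{r'})\setminus D'$ has distance exactly $r'$ from $\mathcal P$. Its nearest point on $I$ is not a vertex, because all such points were covered by the disks. So it is interior to the outer flat side of the piece, which gives (ii) for these pieces.
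\end{proof}

\subsection{Recovery sequences}

\begin{proof}[Proof of Theorem~\ref{t.main}]
1. \emph{Obstacles.} Choose $A$ and $t$ so that \eqref{e.profile} and \eqref{e.inside} hold. Choose $\sigma$ as in Lemma~\ref{l.stable}, and so small that $|\zeta(x,0)|>2\sigma$ when $|d_D(x)|\ge r/2$. None of these constants depends on $\eta$. For fixed $\eta$ and small $\ep$, let $O_{j,\ep}$ be the sets given by Lemma~\ref{l.cover} and Proposition~\ref{p.curved}, and put
\[
O^-=\big(\overline{\Omega_\ep}\cap\{\zeta\le-\sigma\}\big)\cup\bigcup_jO_{j,\ep}.
\]
By \eqref{e.inside} and $G_j\subset D$, we have $O^-\subset\{\zeta<0\}$. Each compact subset of $D'\times\{0\}$ has a fixed neighborhood whose intersection with $\overline{\Omega_\ep}$ lies in $O^-$ for small $\ep$. So the exceptional points of Proposition~\ref{p.curved} are interior to $O^-$. The tops of the $O_{j,\ep}$ lie in $\{\zeta\le-c\gamma t/2\}$. Hence there is $s_0>0$, independent of $\eta$, such that
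\begin{equation}\label{e.strict}
O^-\text{ is $\Lambda$-strict at all of its points with }\zeta>-s_0 .
\end{equation}
The dual construction gives a set $O^+\subset\{\zeta>0\}$. Let $E_\ep$ minimize
\[
J_\ep(E')=F_\ep(E')+\Lambda\big||E'|-|E|\big|
\]
among sets with $O^-\cap\Omega_\ep\subset E'\subset\Omega_\ep\setminus O^+$.

2. \emph{Convergence.} The set $\hat E\cap\Omega_\ep$ is admissible. In $\{z\le\ep\}$, all admissible sets agree with it outside $\{|d_D|<\eta\}$. So their wall energies, and their traces on $\{z=0\}$, differ by $O(\eta)$. Let $E'_\ep$ agree with $E_\ep$ in $\{z>0\}$ and with $\hat E$ in $\{z\le0\}$. The inequality $J_\ep(E_\ep)\le J_\ep(\hat E\cap\Omega_\ep)$ then gives
\[
J(E_\ep')\le J(\hat E)+C(\eta+\ep).
\]
By compactness and Lemma~\ref{l.stable}, $|E_\ep\Delta E|$ is as small as we wish when $\eta$, and then $\ep$, are small.

The set $E_\ep$ is outward $\Lambda$-minimizing in $\{\zeta<0\}$ and inward $\Lambda$-minimizing in $\{\zeta>0\}$. Given $s>0$, the density estimates of Lemma~\ref{l.density} therefore imply, for small $\eta$ and $\ep$,
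\[
V(E_\ep)\subset\{\zeta>-s\},\qquad\overline{E_\ep}\subset\{\zeta<s\}.
\]
We now let $\eta=\eta(\ep)\to0$ slowly. Then $E_\ep$ converges to $E$.

3. \emph{The constraints are inactive.} The set $V(E_\ep)$ is a dual $\Lambda$-subsolution in $\{\zeta<0\}$ and avoids the interior of $O^-$. By Step 2 and \eqref{e.strict}, it is disjoint from $O^-$. Dually, $\overline{E_\ep}$ is disjoint from $O^+$.

Suppose that $|E_\ep|>|E|$ along a sequence. Near an interior point of $\Sigma$, the set $E_\ep$ is then inward $(-\Lambda)$-minimizing in sufficiently small balls. So $\overline{E_\ep}$ is a $(-\Lambda)$-subsolution there, and in the limit $\lambda\le-\Lambda$, which is false. Dually, $|E_\ep|<|E|$ would give $\lambda\ge\Lambda$. Thus $|E_\ep|=|E|$ for small $\ep$.

4. \emph{Local minimality.} Fix $\ep$. Let $2s_1>0$ be smaller than both $\dist(\overline{E_\ep},O^+)$ and $\dist(V(E_\ep),O^-)$. Let $E'\subset\Omega_\ep$ have finite perimeter, with $|E'\Delta E_\ep|$ small. Apply \eqref{e.cut} to $E'$ with $u=\dist(\cdot,O^+)$, and note that $v(s_1)\le|E'\Delta E_\ep|$.

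Suppose that removing $\{u<s\}$ from $E'$ strictly increases $J_\ep$ for almost every $s<s_1$. Then $v>0$ and $cv^{2/3}\le2v'+\Lambda v$ on $(0,s_1)$. Since $v$ is small, this gives $v(s_1)\ge cs_1^3$, a contradiction. So we can remove a neighborhood of $O^+$ from $E'$ without increasing $J_\ep$. Dually, we can then add a neighborhood of $O^-$. The resulting set is admissible, and therefore $J_\ep(E')\ge J_\ep(E_\ep)$.

In particular $E_\ep$ is an $L^1$-local minimizer of $F_\ep$ at fixed volume. By the regularity theorem it is a classical solution of \eqref{e.EL}.
\end{proof}

\section{Examples}

In this section $h=0$.

\subsection{Large hysteresis in every direction}
A thin network of wettable rings lowers the receding angle and barely changes $\bar\theta$.

\begin{lemma}\label{l.rings}
Let $0<\theta_1<\theta_2<\pi$, $\max\{\cos(\theta_1/2),|\cos\theta_2|\}<\kappa<1$, and $\eta>0$. There is a smooth periodic $\beta_1$, with values in $[\cos\theta_2,\kappa]$ and mean less than $\cos\theta_2+\eta$, with the following property. Every smooth periodic $\beta$ with $|\beta|\le\kappa$ which is sufficiently close to $\beta_1$ in $L^1([0,1]^2)$ has $\thrc\le\theta_1$ on $S^1$.
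\end{lemma}

\begin{proof}
Let $H=H_0(4,\theta_1/2,\theta_1,\kappa,0)+1$. This depends on $\beta$ only through $\kappa$. Put
\[
\psi=|x|+z\cot(\theta_1/2)-z^2/H^2-R,\qquad\mathcal K=\{\psi<0,\ 0<z<H\},
\]
with $R$ so large that $\dv\nu_\psi\le-c<0$ on $\overline{\mathcal K}\cap\{\psi\ge-1\}$. For small $s>0$, the lattice translates of the annulus $R-s\le|x|\le R$ cover an arbitrarily small fraction of the plane. So we can choose $\beta_1$ with the required range and mean, equal to $\kappa$ on these annuli.

Let $E$ minimize the energy for $\beta$ among sets $\mathcal K\setminus Z$ with $Z\subset\mathcal K\cap\{\psi\ge-s,\ z\le H-1\}$. On the annulus we have $\nu_\psi\cdot e_3\le\beta_1$. By the divergence theorem, removing $Z$ from $\mathcal K$ increases the energy for $\beta_1$ by at least $c|Z|$. Hence $c|\mathcal K\setminus E|\le\|\beta-\beta_1\|_{L^1(B_R)}$.

The set $E$ is outward minimizing in $\{\psi<0,\ z<H\}$. If $\beta$ is close to $\beta_1$, the density estimate shows that $V(E)$ avoids $\{\psi\le-s/2,\ z\le H-1\}$. So $E$ is inward minimizing near each interface point with $z<H-1$, and $\overline E$ is a subsolution in $\{z<H-1\}$. It contains the wall points with $|x|\le R-1$. For every $e$, a lattice translate of $\overline E$ is therefore a compact $(e,\theta_1/2,4)$-barrier of size $H-1$. Now apply Corollary~\ref{c.finite}.
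\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.examples}(i)]
Apply Lemma~\ref{l.rings} with a slightly larger $\theta_2$, and use $\thac\ge\bar\theta$. Theorem~\ref{t.main} then applies to every strictly stable smooth drop with contact angles in $(\theta_1,\theta_2)$.

Given a bounded smooth domain $D$, let $w$ solve $-\Delta w=1$ in $D$ with $w=0$ on $\partial D$. For small $\lambda>0$, the implicit function theorem gives a graph over $D$ with mean curvature $\lambda$ and zero boundary values, of the form
\begin{equation}\label{e.graph}
z=\lambda w+o(\lambda)\qquad\text{in }C^2(\overline D).
\end{equation}
Its contact angle is positive by Hopf's lemma. It is strictly stable because $\nu_3$ is a Jacobi field which is positive up to the boundary.
\end{proof}

\subsection{Forced facets}

\begin{proof}[Proof of Theorem~\ref{t.examples}(ii)]
1. \emph{The drop.} Let $D$ be a smooth convex domain obtained by attaching two fixed caps to the ends of $(-1,1)\times[-L,L]$. As $L\to\infty$, the function $w$ converges locally to $(1-x_1^2)/2$. So $|\nabla w|\to1$ at the midpoints of the two sides.

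On each cap $|\nabla w|\le|\nabla w_\infty|$, where $w_\infty\le1/2$ is the solution in the semi-infinite domain with that cap. At a point $x_0$ of the cap, with outer normal $e$, put $s=(x_0-x)\cdot e$. On the part of this domain where $s<1$, the function $s-s^2/2-w_\infty$ is bounded and harmonic. Its boundary values are nonnegative and not identically zero. Hopf's lemma gives $|\nabla w_\infty(x_0)|<1$. By compactness, $|\nabla w|\le1-c$ on the closed caps, uniformly in $L$.

For large $L$ and small $\lambda$, the drop \eqref{e.graph} therefore admits angles $\theta_1,\theta_2$ with
\[
0<\theta_1<\min_\Gamma\theta,\qquad\max_{\rm caps}\theta<\theta_2<\max_\Gamma\theta<\pi/2 .
\]

2. \emph{The pattern.} Take $\kappa$ and $\beta_1$ from Lemma~\ref{l.rings}, with small $\eta$. Let $\chi(x_1)\in[0,1]$ be smooth and periodic, with $\chi(0)=1$ and very small mean. Define
\[
\beta=(1-\chi)\beta_1-\kappa\chi,\qquad\beta_0=(1-\chi)\cos\theta_2-\kappa\chi\le\beta .
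\]
Let $\theta_\sharp$ be the Cassie--Wenzel angle of $\beta_0$. We can arrange that both $\theta_\sharp$ and the angle $\bar\theta$ of $\beta$ lie strictly between $\max_{\rm caps}\theta$ and $\max_\Gamma\theta$.

For $\beta$ we have $\thrc\le\theta_1$ and $\tha\ge\bar\theta$. Planes through the line $x_1=0$ show that $\tha(\pm e_1)\ge\arccos(-\kappa)>\pi/2$. The curve $\Gamma$ has no concave points. So \eqref{e.criterion} holds with a positive margin, and the drop is a limit of local minimizers.

3. \emph{Other directions.} We claim that $\tha(e)\le\theta_\sharp$ for $e\ne\pm e_1$. Otherwise choose $\theta_\sharp<\theta'<\theta''<\tha(e)$. In the medium $\beta_0$ we have $\thrc\le\theta_\sharp$. So Proposition~\ref{p.curved} applies in that medium, with the unit disk, $\Gamma_0=\{e\}$, the angle $\theta'$, $\Lambda=0$ and small $t$. Let $O_\ep$ be the resulting sets.

By the dual of \eqref{e.normalized} and a lattice translation, there is a dual subsolution $V\subset\{\ell_{e,\theta''}\ge1-C\ep\}$ for $\beta(\cdot/\ep)$ which meets $O_\ep$. Since $\beta_0\le\beta$, it is also a dual subsolution for $\beta_0(\cdot/\ep)$. So are all its translates in the $x_2$ direction.

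Slide $V$ in this direction, increasing $x\cdot e$, until it last meets $O_\ep$. It then avoids the interior of $O_\ep$. A contact point satisfies
\[
x\cdot e+z\cot\theta''\ge1-C\ep,\qquad|x|+z\cot\theta'-Az^2\le1+C\ep,\qquad0\le z\le t .
\]
As $t$ is small, these inequalities force $(x,z)\to(e,0)$ when $\ep\to0$. This contradicts the strictness of $O_\ep$ and proves the claim.

By Theorem~\ref{t.necessary}, every smooth limit of solutions has $e(x)=\pm e_1$ on the relatively open set $\{\theta>\theta_\sharp\}\subset\Gamma$. The contact line is straight there.
\end{proof}

\end{document}
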